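\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\PD}{PD}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\hol}{hol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title[Fukaya categories without split-generators]
{Fukaya categories without split-generators for certain simply connected $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We show that the Fukaya category of a closed simply connected
  symplectic manifold with integral symplectic class need not be
  split-generated by finitely many, or even countably many, embedded
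  Lagrangians. The examples are Fintushel--Stern surgeries along the
  figure-eight knot, and some are homeomorphic to the $K3$ surface.
  Each contains a Lagrangian torus which bounds no holomorphic discs
  and which, for a generic local system, has zero Floer cohomology
  with any prescribed brane.
\end{abstract}

\maketitle

\section{Introduction}

A closed symplectic manifold $(X,\omega)$ may have ``enough
Lagrangians'' in any of the following senses. Here a brane is a
Lagrangian together with the data needed for Floer theory.
\begin{itemize}
\item Nondegeneracy. For some finite collection of branes, the
  closed-open map from the quantum cohomology of $X$ to the Hochschild
  cohomology of the collection is injective. The map is then an
  isomorphism \cite{AFOOO}, as Kontsevich \cite{Ko} predicted for the
  Fukaya category.

\item Finite split-generation. Every brane can be built from a fixed
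  finite collection by taking cones and direct summands.

\item Finite detection. There are branes $G_1,\dots,G_k$ such that
  every brane $L$ with $HF(L,L)\neq 0$ has $HF(G_j,L)\neq 0$ for some
  $j$.
\end{itemize}
Each condition implies the next. The first implication is Abouzaid's
generation criterion \cite{Ab}, proved for closed manifolds by
Abouzaid, Fukaya, Oh, Ohta and Ono \cite{AFOOO}.

Split-generators have been found for surfaces of higher genus
\cite{Se2,Ef}, the quartic surface \cite{Se}, and Fano hypersurfaces
\cite{Sh}. In \cite{HK}, Hacking and Keating prove homological mirror
symmetry for every $K3$ surface with an integral K\"ahler class, so
these have split-generators too. In \cite{Ga}, Ganatra reduces
nondegeneracy to algebraic properties of a collection of branes, and
finite split-generation is a standing hypothesis in work such as
\cite{Ka}.

Some hypothesis on $X$ is needed for these properties. An irrational
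form may vanish on no nonzero integral class, which makes Lagrangians
scarce. A manifold with infinite fundamental group, such as
Thurston's, may have a mirror that is not algebraic; see \cite{Ab2}.
This leaves the question whether a \emph{simply connected} closed
manifold with \emph{integral} symplectic class always has a
split-generator. We know of no earlier counterexample. We show that
the answer is no, already for manifolds homeomorphic to the $K3$
surface. Even detection fails, and it fails for countable collections
(Theorem~\ref{thm:main} and Corollary~\ref{cor:main}).

Our branes are all the closed oriented embedded Lagrangians, with local
systems of any finite rank for which the curvature vanishes. In
dimension four their Floer cohomology can be defined without virtual
techniques, and that is the definition we use. The result excludes
nondegeneracy for collections of these branes in any model of the
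Fukaya category which has these Floer groups and satisfies the
generation criterion. We do not carry out the comparison with the
virtual model of \cite{AFOOO}, and we do not treat immersed
Lagrangians.

In \cite{Kn}, Knapp studies the Lagrangian tori $S^1\times\gamma$ in
link surgery manifolds, where $\gamma$ is a curve on the fiber of the
link. He shows that holomorphic discs on these tori are confined to the
aspherical link portion, so that they are constant although the
ambient manifold is simply connected. He also observes that the
monodromy moves the tori by Lagrangian isotopies. These two ideas are
the basis of our argument. Knapp confines discs by degenerating the
fiber sum. We use a Maslov index count instead, which gives one almost
complex structure for discs of all areas and for whole families of
tori.

We then let $r$ be the rank of the Floer cohomology of an arbitrary
brane with such a torus, for a generic local system on the torus.
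Fukaya's trick \cite{Fu,Ab2} shows that $r$ does not change under the
monodromy. A Lagrangian cobordism, used as in Biran--Cornea \cite{BC},
gives a rank inequality of the kind Keating \cite{Ke} proved for
iterated Dehn twists. The monodromy of the figure-eight knot has trace
$3$, and as a result the inequality reads $3r\le 2r$.

\section{Construction}\label{sec:construct}

Let $(Y,\omega_Y)$ be a closed symplectic $4$-manifold with
$[\omega_Y]$ rational, and let $F\subset Y$ be a symplectic torus of
square zero and area $1$. Assume that
\begin{equation}\label{eq:Y}
  \pi_1(Y\setminus F)=1,\qquad c_1(Y)=-m\PD[F]\quad\text{with } m\ge 0,
\end{equation}
and put $N=m+2$. Examples are given in Section~\ref{sec:ex}.

Write $T^2=(\R/\Z)^2$, with coordinate $z=\theta+it$ and area form
$d\theta\wedge dt$. A framing of $F$ lets us identify a neighborhood of
$F$ symplectically with $T^2\times D'$, where $D'$ is a disc with
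coordinate $w'$. Let $Y^\circ$ be the closure of its complement. The
form $dz\wedge dw'$ trivializes the canonical bundle over
$\partial Y^\circ$, and so defines a relative Chern class in
$H^2(Y^\circ,\partial Y^\circ)\cong H_2(Y^\circ)$. By \eqref{eq:Y} this
class is $m[F]$ plus a class in the kernel of $H_2(Y^\circ)\to H_2(Y)$.
The kernel consists of the rim classes $\delta\times\partial D'$ with
$\delta\in H_1(T^2)$, and a change of framing changes the relative
Chern class by an arbitrary rim class. We choose the framing so that
the relative Chern class is $m[F]$.

Next let $S=\R^2/\Z^2$ with area form $dx_1\wedge dx_2$. Let
$D\subset S$ be the disc of radius $1/10$ about the origin, with
coordinate $w$, and let $\Sigma=S\setminus\Int D$. Put
\[
  A=\begin{pmatrix}2&1\\1&1\end{pmatrix},\qquad
  v=\begin{pmatrix}1\\0\end{pmatrix}.
\]
Then $A-I$ is invertible over $\Z$, and
\begin{equation}\label{eq:trace}
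  Av+A^{-1}v=3v.
\end{equation}
By Moser's theorem there is an area preserving diffeomorphism $\phi$ of
$S$ which is the identity near $D$ and acts on homology by $A$. The
mapping torus of $\phi|_\Sigma$ is the exterior of the figure-eight
knot. Its product with a circle is
\[
  W=(S^1\times\R\times\Sigma)\big/\,(\theta,t+1,x)\sim(\theta,t,\phi(x)),
\]
with symplectic form $d\theta\wedge dt+dx_1\wedge dx_2$ and projection
$p:W\to T^2$. Note that $W$ is aspherical and that
$\partial W=T^2\times\partial D$. Let $\A$ be an annulus of any area.
Gompf's sum \cite{Go} gives a symplectic form $\omega$ on the knot
surgery manifold \cite{FS}
\[
  X=W\cup(T^2\times\A)\cup Y^\circ,
\]
which is a product on the neck $T^2\times\A$. We now write $F$ for any
of the tori $T^2\times\{\mathrm{pt}\}$ in the neck.

The manifold $X$ is simply connected. Indeed, $\pi_1(X)$ is the
quotient of $\pi_1(W)$ by the normal closure of $\pi_1(\partial W)$.
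Killing $\partial D$ makes the fiber group $\Z^2$, and killing the
$\theta$ and $t$ circles leaves $\Z^2/(A-I)\Z^2=0$. We can also make
$[\omega]$ integral. As $A-I$ is invertible, $W$ has the homology of
$T^2$, so $H_2(W)$ is generated by $[F]$. By Mayer--Vietoris, $H_2(X)$
is generated by $[F]$, $H_2(Y^\circ)$ and one class $C$ with
$C\cdot F=1$. Only $C$ can have irrational area. Increasing the area of
$\A$ adds a multiple of $\PD[F]$ to $[\omega]$, so we can make the area
of $C$ rational. A rescaling of $\omega$, which has no effect on the
arguments below, then makes $[\omega]$ integral.

For a nonseparating simple closed curve $\gamma\subset\Int\Sigma$ and
$t\in\R$, the torus
\[
  L(\gamma,t)=S^1\times\{t\}\times\gamma\subset W
\]
is Lagrangian, and $L(\gamma,t+1)=L(\phi(\gamma),t)$. We compute its
Maslov class. Since $\phi$ is isotopic to the linear map $A$, the
mapping torus of $\phi:S\to S$ has a nowhere zero vertical vector field
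$\xi$ which is homotopic to a constant field on each fiber. After
rotating $\xi$ by $e^{2\pi ikt}$ for a suitable $k$ and deforming it,
we may assume that it is constant on $S^1\times D$. The frame
$(\partial_\theta,\xi)$ trivializes the canonical bundle over $W$, and
on $\partial W$ this trivialization is homotopic to $dz\wedge dw$. The
curve $\gamma$ is isotopic in $S$ to a straight line, so it has winding
number zero relative to $\xi$. Hence $L(\gamma,t)$ has zero Maslov
class relative to this trivialization.

Across the neck the two disc coordinates are related, up to homotopy,
by $w'=1/w$. Thus $dz\wedge dw$ and $dz\wedge dw'$ are joined by a
section of the canonical bundle with two positive zeros along copies of
$F$. The Chern class of the canonical bundle of $X$, relative to the
trivialization over $W$, is therefore dual to $(m+2)[F]$. For a sphere
$u$, respectively a disc $u$ with boundary on $L(\gamma,t)$, we get
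\begin{equation}\label{eq:maslov}
  c_1(u)=-N\,(u\cdot F),\qquad \mu(u)=-2N\,(u\cdot F).
\end{equation}

We need five particular curves in $\Sigma$. Let $\gamma_k=\{x_2=k/4\}$
for $k=1,2,3$. These have class $v$. Let $b=\{x_1+x_2=1/2\}$, which has
class $A^{-1}v$ and meets each $\gamma_k$ once. Lagrangian surgery
\cite{Po} of $b$ with $\gamma_1\sqcup\gamma_2\sqcup\gamma_3$ at the
three intersection points gives a simple closed curve of class
$A^{-1}v\pm3v$, the sign depending on the order of the two Lagrangians.
We take the minus sign and call the result $b'$. By \eqref{eq:trace},
$b'$ has class $\pm Av$.

The trace of this surgery is an embedded Lagrangian cobordism
$V_0\subset\Int\Sigma\times\C$, whose projection to $\Sigma$ lies in a
small neighborhood of $b\cup\gamma_1\cup\gamma_2\cup\gamma_3$; see
\cite[Section 6.1]{BC}. Outside the interior of a large closed disc
$\Delta\subset\C$ centered at $0$, it is cylindrical over three
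horizontal rays. Two rays point left, and over them lie $b$ and
$\gamma_1\sqcup\gamma_2\sqcup\gamma_3$. One points right, and over it
lies $b'$. The surface $V_0$ is obtained by joining three annuli to a
fourth by one band each, so it is a sphere with five ends. The four
left ends form a basis of $H_1(V_0)$, and the fifth is their sum, up to
signs. Put
\[
  V=S^1\times\{0\}\times V_0\subset W\times\C .
\]
This is an orientable spin Lagrangian in $X\times\C$. The homology of
$V_0$ and of $V$ in degree one is generated by their ends, so both have
zero Maslov class relative to the trivializations given by $\xi$. In
particular \eqref{eq:maslov} holds for discs on $V$, with $F$ replaced
by $F\times\C$.

Finally, the five ends of $V$ are Lagrangian isotopic. The tori
\begin{equation}\label{eq:family}
  L_{t,s}=L(\{x_2=s\},t),\qquad (t,s)\in[0,1]\times[1/4,3/4],
\end{equation}
include the three tori $L(\gamma_k,0)$, and also
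$L(\gamma_2,1)=L(\phi(\gamma_2),0)$. Nonseparating curves in $\Sigma$
are determined up to isotopy by their homology classes up to sign
\cite{FM}. So $\phi(\gamma_2)$ is isotopic to $b'$ and $\phi(b)$ is
isotopic to $\gamma_2$. We fix such isotopies and obtain three paths of
tori,
\begin{equation}\label{eq:paths}
  \begin{gathered}
    L(\phi(\gamma_2),0)\rightsquigarrow L(b',0),\\
    L(b,0)\rightsquigarrow L(b,1),\qquad
    L(b,1)=L(\phi(b),0)\rightsquigarrow L(\gamma_2,0).
  \end{gathered}
\end{equation}

\section{Calculation of Floer Cohomology}

We work over the Novikov field $\Lambda$ of series
$\sum a_jq^{\lambda_j}$ with $a_j\in\C$, $\lambda_j\in\R$ and
$\lambda_j\to\infty$. Its valuation ring is $\Lambda_0$. As in
\cite{Se}, each Lagrangian carries its own almost complex structure.
All almost complex structures are tame.

A sphere or disc is \emph{simple} if its injective points are dense. We
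use two standard facts about such curves. First, by Lazzarini's theorem
\cite{La}, the relative homology class of a nonconstant holomorphic
disc is a sum, with positive coefficients, of classes of simple discs
with the same boundary condition. Second, if $J$ is generic among the
structures that are fixed outside an open set, then the simple curves
meeting that set are regular, also in families \cite{MS}. In dimension
$2n$, unparametrized spheres and discs have expected dimensions
$2n-6+2c_1$ and $n-3+\mu$.

Call $J$ \emph{admissible} for an oriented Lagrangian $G$ if every
nonconstant $J$-sphere has $c_1>0$ and every nonconstant $J$-disc on
$G$ has $\mu\ge2$. Maslov indices on $G$ are even. So the two facts
show that, for any closed oriented $G\subset X$, a generic $J$ is
admissible and its discs of Maslov index two are regular. A
\emph{brane} in $X$ consists of such a pair $(G,J_G)$, a spin structure
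on $G$, and a local system $\cE$ of free $\Lambda_0$-modules of finite
rank, for which the curvature
\[
  \sum_u\pm\, q^{\omega(u)}\hol_{\cE}(\partial u)
\]
vanishes. The sum is over the discs of Maslov index two whose boundary
passes through a generic point of $G$. We denote a brane by its
Lagrangian. (Lagrangians with nonzero scalar curvature belong to other
summands of the Fukaya category, and have no morphisms to our tori.)
For transverse branes, the Floer differential counts strips of index
one for a generic path $J_\tau$, $\tau\in[0,1]$, joining their two
structures. Each strip is weighted by its sign, its holonomies, and $q$
raised to its area.

We also use Floer cohomology in $X\times\C$, but only for pairs
$(G\times\eta,V)$. Here $G$ is a brane in $X$, and $\eta\subset\C$ is a
properly embedded line that is straight and vertical outside a compact
set. All structures used for these pairs equal $J_\tau\oplus i$ outside
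a compact set, for one fixed generic path $J_\tau$. The following
lemma, an argument from \cite[Section 4.2]{BC}, controls the projection
$\pi$ to $\C$.

\begin{lemma}\label{lemma:open}
  Let $B\subset\C$ be a closed disc and $\Gamma\subset\C$ a finite
  union of properly embedded rays and lines. Let $u$ be a holomorphic
  sphere, disc or strip in $M\times\C$ with relatively compact image,
  for a structure which has the form $J\oplus i$ outside
  $M\times\Int B$; here $J$ may depend on the domain. Suppose that
  $\pi\circ u$ takes the boundary and the limits at the ends into
  $B\cup\Gamma$. Then either $\pi\circ u$ is constant with value
  outside $\Int B$, or the following hold.
  \begin{enumerate}
  \item The map $\pi\circ u$ is open on the interior of the preimage of
    $\C\setminus\Int B$, and it misses every unbounded component of
    $\C\setminus(B\cup\Gamma)$.
  \item If all components are unbounded, the preimage of $\Int B$ is
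    dense.
  \end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemma:open}]
  Suppose that $\pi\circ u$ takes a constant value $y\notin\Int B$ on
  an open set. As $M\times\{y\}$ is a complex submanifold, unique
  continuation gives $\pi\circ u\equiv y$. Otherwise $\pi\circ u$ is
  holomorphic and nowhere locally constant on the set in (1), so it is
  open there. Its image then meets each component of
  $\C\setminus(B\cup\Gamma)$ in a bounded set which is open and closed.
  This proves (1). In the situation of (2), an open set missing the
  preimage of $\Int B$ would have an open image inside
  $\partial B\cup\Gamma$, which is impossible.
\end{proof}

\begin{lemma}\label{lemma:floer}
  Floer cohomology is defined for any two branes in $X$, and for the
  pairs $(G\times\eta,V)$ when $V$ has an admissible structure with no
  nonconstant discs. It is unchanged by compactly supported Hamiltonian
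  isotopy, and by moving the structure of a brane along a path of
  admissible structures. If a rank one brane $L\subset X$ bounds no
  nonconstant discs, then $HF(L,L)\cong H^*(L;\Lambda)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemma:floer}]
  The constructions are those of \cite{Fl,Oh}, with orientations as in
  \cite[Chapter 8]{FOOO}. What has to be checked is compactness. In
  $X\times\C$, Lemma~\ref{lemma:open} keeps all strips in a compact
  set, if we take $B$ to contain all the perturbations. On
  $G\times\eta$ we use $J_G\oplus i$. Its discs have constant
  projection to $\C$, so it is admissible and the curvature is zero.

  It remains to consider bubbling in the moduli spaces of dimension at
  most one that define the differential, the continuation maps and
  their homotopies. These involve families of structures with at most
  three parameters. The structures are generic in the interior of the
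  strip and admissible along its boundary. By \eqref{eq:maslov}, Chern
  numbers are divisible by $N\ge2$, and the ambient dimension is at
  most $6$. A simple sphere with $c_1<0$ thus has expected dimension at
  most $-4+3$, so none occurs. Simple spheres with $c_1=0$ sweep out a
  set of codimension four in the product of the parameter space and the
  manifold. Our strips with an interior marked point sweep out a set of
  dimension at most three, so they miss these spheres, as in
  \cite{HS}. Any other sphere bubble lowers the index by at least four,
  and a disc bubble lowers it by at least two.

  So the only possible limit with a bubble is a constant strip with one
  disc of Maslov index two attached, and it appears only in the
  computation of $d^2$. These limits contribute the difference of the
  two curvatures \cite{Oh}, which is zero. For the last statement, the
  same analysis applies to the Piunikhin--Salamon--Schwarz maps
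  \cite{Al}, which are mutually inverse when there are no discs.
\end{proof}

\begin{lemma}\label{lemma:nodiscs}
  There is an almost complex structure $J$ on $X$ with no nonconstant
  spheres, and with no nonconstant discs on any torus in the families
  \eqref{eq:family} and \eqref{eq:paths}.
\end{lemma}

From now on these tori always carry this structure. Any spin structure
and any $\rho\in\Hom(H_1(L),\C^*)\cong(\C^*)^2$ then make such a torus
$L$ into a brane $(L,\rho)$.

\begin{proof}[Proof of Lemma \ref{lemma:nodiscs}]
  Begin with a structure which is a product on the neck and on thin
  collars of $\partial W$ and $\partial Y^\circ$. On $W$ we take it to
  be $i$ on the planes spanned by $\partial_\theta,\partial_t$, and a
  complex structure $j_t$ on the fibers. Then $p$ is holomorphic. On
  the rest of $Y^\circ$ we take it to be generic. A sphere in $Y^\circ$
  has $c_1=0$ and expected dimension $-2$, and it cannot lie in the
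  aspherical collar. So $Y^\circ$ contains no nonconstant spheres.

  Let $U=T^2\times\A'$, where $\A'$ is an open concentric annulus with
  closure in $\Int\A$. Let $J$ be any structure that agrees with the
  above outside $U$, and let $u$ be a nonconstant $J$-sphere or a
  nonconstant $J$-disc on some $L(\gamma,t)$. We claim that
  $u\cdot F\ge1$ and that $u$ meets $U$.

  The hypersurfaces $\partial W$ and $\partial Y^\circ$ are unions of
  holomorphic copies of $F$, and $u$ is not contained in any of these
  tori. If $u$ meets one of the hypersurfaces, then $u\cdot F\ge1$ by
  positivity of intersections. In that case $u$ meets both of them, and
  so crosses $U$. Suppose instead that $u$ meets neither. If $u$ is a
  sphere, it lies in $W$, in the neck or in $Y^\circ$. The first two
  are aspherical and the third has been excluded. If $u$ is a disc, it
  lies in $W$. Then $p\circ u$ is a holomorphic disc in $T^2$ with
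  boundary on $S^1\times\{t\}$, so it is constant. Thus $u$ lies in a
  fiber $\Sigma$ with boundary on $\gamma$. Since
  $\pi_2(\Sigma,\gamma)=0$, it is constant too. This proves the claim.

  Now take $J$ generic on $U$. By \eqref{eq:maslov}, simple spheres
  have expected dimension at most $-2-2N$. Simple discs on the members
  of a family with at most two parameters have expected dimension at
  most $-1-2N+2$. Both numbers are negative, so there are no simple
  spheres or discs. Hence there are no nonconstant ones.
\end{proof}

\begin{lemma}\label{lemma:nodiscs2}
  There is an almost complex structure $\tilde J$ on $X\times\C$, equal
  to $J\oplus i$ outside $X\times\Int\Delta$, with no nonconstant
  spheres and no nonconstant discs on $V$.
\end{lemma}

Unlike the tori, $V$ bounds topological discs of positive area in
$W\times\C$. They come from the rectangles that $b$ and the $\gamma_k$
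cut out of $\Sigma$. So we need an extra step.

\begin{proof}[Proof of Lemma \ref{lemma:nodiscs2}]
  Let $\Sigma'\subset\Int\Sigma$ be a compact subsurface whose interior
  contains the projection of $V_0$. Let $J'$ be a structure on
  $\Int\Sigma\times\C$ which is generic on
  $\Int\Sigma'\times\Int\Delta$ and equals $j_0\oplus i$ elsewhere.
  Consider a simple $J'$-disc on $V_0$. It does not lie in a slice
  $\Sigma\times\{y\}$ with $y\notin\Int\Delta$, because the ends of
  $V_0$ are nonseparating curves. Its boundary lies over
  $\Int\Sigma'$, so by Lemma~\ref{lemma:open}(2) it meets
  $\Int\Sigma'\times\Int\Delta$. It is therefore regular. But it has
  Maslov index zero, so its expected dimension is $-1$. It follows that
  $V_0$ bounds no nonconstant $J'$-discs.

  On $W\times\C$ define $\tilde J$ to be $i$ on the planes spanned by
  $\partial_\theta,\partial_t$. On the fibers $\Sigma\times\C$ let it
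  be $J'$ over $t=0$, and interpolate to $j_t\oplus i$ within
  $\Sigma'\times\Delta$ as $t$ moves away from $0$. On the rest of
  $X\times\C$ let $\tilde J$ be $J\oplus i$, perturbed generically on
  $U\times\Int\Delta$.

  Let $u$ be a simple sphere or a simple disc on $V$. As in
  Lemma~\ref{lemma:nodiscs}, there are two cases. Suppose first that
  $u$ misses $\partial W\times\C$ and $\partial Y^\circ\times\C$. It is
  not a sphere, for the same reasons as before. So it is a disc in
  $W\times\C$, and its projection to $T^2$ is constant. It is then a
  $J'$-disc on $V_0$, which is impossible.

  Otherwise $u\cdot(F\times\C)\ge1$ and $u$ meets $U\times\C$. By
  Lemma~\ref{lemma:nodiscs}, $u$ does not lie in a slice $X\times\{y\}$
  with $y\notin\Int\Delta$. By Lemma~\ref{lemma:open}(2) it meets
  $U\times\Int\Delta$, and so it is regular. In dimension six its
  expected dimension is $2c_1(u)$ or $\mu(u)$, and both are at most
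  $-2N$. So there are no simple spheres or discs, and hence no
  nonconstant ones.
\end{proof}

Fix a brane $G$ in $X$. For a torus $L$ in our families, define
\[
  r(L)=\min_{\rho}\ \dim_\Lambda HF\bigl(G,(L,\rho)\bigr).
\]
Changing the spin structure of $L$ amounts to multiplying $\rho$ by a
character with values $\pm1$, so $r(L)$ does not depend on it.

\begin{lemma}\label{lemma:rank}
  The minimum $r(L)$ is attained for all $\rho$ outside a proper
  algebraic subset of $(\C^*)^2$, and it is constant along each of the
  families \eqref{eq:family} and \eqref{eq:paths}. On $L_{t,s}$ it is
  attained by the trivial local system for all $(t,s)$ outside a
  countable union of lines.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemma:rank}]
  Write the family as $L_\sigma$, fix a parameter $\sigma_0$, and put
  $L=L_{\sigma_0}$. After a Hamiltonian isotopy we may assume that $G$
  is transverse to $L$. Choose a generic path $J_\tau$ from $J_G$ to
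  $J$. For $\sigma$ in a small convex neighborhood of $\sigma_0$, there
  is a smooth family of diffeomorphisms $\psi_\sigma$ of $X$ with
  \[
    \psi_{\sigma_0}=\mathrm{id},\qquad \psi_\sigma(G)=G,\qquad
    \psi_\sigma(L)=L_\sigma .
  \]
  We shrink the neighborhood so that all the structures
  $(\psi_\sigma)_*J_\tau$ and $(\psi_\sigma\psi_{\sigma'}^{-1})_*J$ are
  tame. Integrating Cartan's formula along the segment from $\sigma_0$
  to $\sigma$ gives $\psi_\sigma^*\omega-\omega=d\beta_\sigma$. The
  form $\beta_\sigma$ restricts to zero on $G$. On $L$ it restricts to
  a closed form, whose class $f_\sigma\in H^1(L;\R)$ is the flux of the
  isotopy.

  Let $\sigma'$ run along this segment. The structures
  $(\psi_{\sigma'})_*J_G$ are admissible for $G$. Their discs have the
  same areas as those of $J_G$, with homotopic boundaries, so the
  curvature stays zero. The structures
  $(\psi_\sigma\psi_{\sigma'}^{-1})_*J$ have no nonconstant spheres,
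  and no nonconstant discs on $L_\sigma$, since $J$ has none on
  $L_{\sigma'}$. By Lemma~\ref{lemma:floer} we may therefore compute
  $HF(G,(L_\sigma,\rho))$ with the path $(\psi_\sigma)_*J_\tau$. Its
  strips are exactly the maps $\psi_\sigma\circ u$, where $u$ is a
  $J_\tau$-strip for the pair $(G,L)$.

  Join each point of $G\cap L$ to a base point of $L$ by a path in $L$.
  The side of $u$ on $L$ then closes up to a class $a(u)\in H_1(L)$. By
  Stokes' theorem, the area of $\psi_\sigma\circ u$ is
  $\omega(u)+f_\sigma(a(u))$, plus terms that depend only on the two
  ends of $u$. After rescaling the generators, the differential for
  $(L_\sigma,\rho)$ is thus
  \[
    d_{\sigma,\rho}=\sum_{a\in H_1(L)}q^{f_\sigma(a)}\rho(a)\,d_a ,
  \]
  where the matrices $d_a$ over $\Lambda$ depend on neither $\sigma$
  nor $\rho$. The sum converges for each $\sigma$ by Gromov compactness
  for $(\psi_\sigma)_*J_\tau$. Each minor of $d_{\sigma,\rho}$ is
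  therefore a convergent series
  \begin{equation}\label{eq:minor}
    \sum_{a\in H_1(L)} q^{f_\sigma(a)}\rho(a)\,m_a ,
  \end{equation}
  where again the $m_a\in\Lambda$ depend on neither $\sigma$ nor
  $\rho$.

  Let $k$ be the largest size of a minor for which some $m_a$ is
  nonzero. Then $d_{\sigma,\rho}$ always has rank at most $k$. For such
  a minor and a fixed $\sigma$, the coefficient of the lowest power of
  $q$ in \eqref{eq:minor} is a nonzero Laurent polynomial in $\rho$.
  Off its zero set the rank is exactly $k$. So
  $r(L_\sigma)=\dim CF(G,L)-2k$ for all $\sigma$ near $\sigma_0$. This
  proves the first statement.

  For the family \eqref{eq:family}, the two components of $f_\sigma$
  are $\pm(t-t_0)$ and $\pm(s-s_0)$. Outside countably many lines, the
  numbers $f_\sigma(a)+\val(m_a)$ with $m_a\ne0$ are pairwise distinct.
  Then \eqref{eq:minor} is nonzero at $\rho=1$. Finitely many such
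  neighborhoods cover the family, which proves the last statement.
\end{proof}

\begin{lemma}\label{lemma:triangle}
  For every brane $G$,
  \[
    \sum_{k=1}^3 r\bigl(L(\gamma_k,0)\bigr)\ \le\
    r\bigl(L(b,0)\bigr)+r\bigl(L(b',0)\bigr).
  \]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemma:triangle}]
  Give $V$ a spin structure and the almost complex structure
  $\tilde J$. The first homology of each of the five end tori injects
  into $H_1(V)$. So restriction from $\Hom(H_1(V),\C^*)\cong(\C^*)^5$
  to the characters of each end is surjective. By
  Lemma~\ref{lemma:rank} we can choose a local system on $V$ whose five
  restrictions all attain the minimum $r$. We use these restrictions
  and omit them from the notation.

  Assume that $G$ is transverse to the five tori, and choose a generic
  path $J_\tau$ from $J_G$ to $J$. Choose a path $\tilde J_\tau$ from
  $J_G\oplus i$ to $\tilde J$ which is generic on $X\times\Int\Delta$
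  and equals $J_\tau\oplus i$ elsewhere. Let $R$ exceed the radius of
  $\Delta$, and let $h$ be a compactly supported function on $\R$ with
  $h'=2R$ on $[-R,R]$. Put
  \[
    \eta_-=\{-R+iy : y\in\R\},\qquad
    \eta_+=\{-R+h'(y)+iy : y\in\R\}.
  \]
  The Hamiltonian $\pm h(y)$, cut off far to the left and right, moves
  $\eta_-$ to $\eta_+$. It carries $J_G\oplus i$ to a structure
  $J_G\oplus j$, which is joined to $J_G\oplus i$ by admissible split
  structures. By Lemma~\ref{lemma:floer},
  \begin{equation}\label{eq:two}
    HF(G\times\eta_-,V)\cong HF(G\times\eta_+,V).
  \end{equation}

  We compute both sides, applying Lemma~\ref{lemma:open} with
  $B=\Delta$ and with $\Gamma$ the union of $\eta_\pm$ and the three
  rays. A strip with constant projection lies over a point where
  $\eta_\pm$ crosses a ray. It is a $J_\tau$-strip for $G$ and the
  corresponding end of $V$. Its linearized operator is the sum of the
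  operator in $X$ and the invertible operator of a constant strip
  between two transverse lines in $\C$. So it is regular, and these
  strips give the Floer differential of $G$ with that end, up to an
  overall sign.

  The line $\eta_+$ crosses only the right ray, and all components of
  $\C\setminus(\Delta\cup\Gamma)$ are unbounded. Near its ends a strip
  does not project into $\Delta$. So by Lemma~\ref{lemma:open}(2),
  every strip has constant projection. The right side of
  \eqref{eq:two} is therefore $HF(G,L(b',0))$.

  The line $\eta_-$ crosses the two left rays, at points $P$ and $P'$.
  There is one bounded component $Q$, which has a right-angled corner
  at each of these points. Let $u$ be a strip with nonconstant
  projection. By Lemma~\ref{lemma:open}(1), near each end $\pi\circ u$
  stays in the quadrant of $Q$ at $P$ or at $P'$. It has boundary on
  two perpendicular lines there, so in the strip coordinate $\zeta$ it
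  differs from the corner by $c\,e^{\pm\pi\zeta/2}$ plus smaller terms,
  with $c\neq0$. It therefore turns from $\eta_-$ to the ray
  counterclockwise at the negative end, and clockwise at the positive
  end. The turns from $\eta_-$ to the ray through $Q$ have opposite
  senses at $P$ and $P'$. Hence one of these points can only be the
  limit at the negative end, and the other can only be the limit at the
  positive end. In particular $u$ passes through $X\times\Int\Delta$,
  so it is regular.

  It follows that the complex on the left of \eqref{eq:two} is the cone
  of a chain map between $CF(G,L(b,0))$ and
  $\bigoplus_kCF(G,L(\gamma_k,0))$, in one direction or the other. So
  the three spaces
  \[
    HF(G,L(b,0)),\qquad \bigoplus_{k=1}^3HF(G,L(\gamma_k,0)),\qquad
    HF(G,L(b',0))
  \]
  form an exact triangle. The dimension of each is at most the sum of
  the dimensions of the other two.
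\end{proof}

\begin{theorem}\label{thm:main}
  Let $(X,\omega)$ be the closed simply connected manifold with
  integral symplectic class constructed in
  Section~\ref{sec:construct}, and let $L=L(\gamma_2,0)$. Then
  \[
    HF\bigl((L,\rho),(L,\rho)\bigr)\cong HF(L_{t,s},L_{t,s})
    \cong H^*(T^2;\Lambda)
  \]
  for all $\rho$ and all $(t,s)$. For every brane $G$ in $X$,
  \[
    HF\bigl(G,(L,\rho)\bigr)=0
  \]
  for all $\rho$ outside a proper algebraic subset of $(\C^*)^2$. With
  the trivial local system on $L_{t,s}$, we have $HF(G,L_{t,s})=0$ for
  all $(t,s)$ outside a countable union of lines.
\end{theorem}

\begin{corollary}\label{cor:main}
  For any countable set of branes $G_1,G_2,\dots$ in $X$, there is a
  brane $L'$ with $HF(L',L')\ne0$ and $HF(G_j,L')=0$ for all $j$. It
  can be taken to be a torus with the trivial local system. Hence no
  countable set of branes split-generates the Fukaya category of $X$.
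\end{corollary}

The last statement holds for any $A_\infty$ category whose objects are
the branes and whose cohomological morphism spaces are their Floer
groups. It also holds if only trivial local systems are allowed.

\begin{proof}[Proof of Theorem \ref{thm:main}]
  The first statement follows from Lemmas~\ref{lemma:floer}
  and~\ref{lemma:nodiscs}. Fix $G$ and put $r=r(L)$. The families
  \eqref{eq:family} and \eqref{eq:paths} connect each of the five ends
  of $V$ to $L$. By Lemma~\ref{lemma:rank}, all five have the same
  minimal rank $r$. Lemma~\ref{lemma:triangle} then gives $3r\le2r$, so
  $r=0$. Both vanishing statements now follow from
  Lemma~\ref{lemma:rank}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
  Countably many lines do not cover a rectangle, so we can take
  $L'=L_{t,s}$ for a suitable $(t,s)$. In the split-closed derived
  category, the objects with no morphisms to $L'$ in any degree are
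  closed under shifts, cones and summands. They include every $G_j$,
  and they do not include $L'$.
\end{proof}

\section{Example}\label{sec:ex}

Let $Y=E(n)$, $n\ge2$, be a projective simply connected elliptic
surface with a section and Euler characteristic $12n$. Let $F$ be a
regular fiber, and choose a rational K\"ahler form giving $F$ area $1$.
The complement of $F$ is simply connected, and the canonical class is
$(n-2)\PD[F]$; see \cite{GS}. So \eqref{eq:Y} holds with $m=n-2$, and
Theorem~\ref{thm:main} applies. The next lemma identifies the topology
of the result.

\begin{lemma}\label{lemma:homeo}
  For any $(Y,F)$ satisfying \eqref{eq:Y}, the manifold $X$ is
  homeomorphic to $Y$, and $c_1(X)$ has divisibility $m+2$.
\end{lemma}

\begin{proof}
  Both $W$ and $T^2\times D'$ have zero Euler characteristic and
  signature, so these invariants agree for $X$ and $Y$. The class of
  $F$ is primitive in $X$ because $C\cdot F=1$. It is primitive in $Y$
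  because its meridian bounds in $Y\setminus F$. The canonical classes
  are dual to $(m+2)[F]$ and $m[F]$, so the two intersection forms have
  the same parity. Both forms are indefinite, since $F$ has square
  zero. They are therefore isomorphic, and Freedman's theorem \cite{Fr}
  applies.
\end{proof}

For $n=2$ we obtain an integral symplectic manifold which is
homeomorphic to the $K3$ surface and whose Fukaya category has no
split-generator. This is in contrast with the projective $K3$ surfaces
of \cite{HK}.

There are infinitely many such examples. Let $Y$ be the knot surgery on
$E(2)$ along a fibered knot of genus $g$, and let $F$ be a fiber
disjoint from the surgery. Perturb and rescale the form so that it is
rational and $F$ has area $1$. The canonical class is $2g\PD[F]$
\cite{FS}. The fundamental group of the complement of two fibers in
$E(2)$ is generated by their meridian. The surgery identifies this
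meridian with the longitude of the knot, and it kills the knot group
because it kills the meridian of the knot. So $Y\setminus F$ is simply
connected, and \eqref{eq:Y} holds with $m=2g$. By
Lemma~\ref{lemma:homeo}, the resulting manifolds $X$ are all
homeomorphic to the $K3$ surface, and their first Chern classes have
divisibility $2g+2$. They are therefore pairwise not deformation
equivalent, and none of their Fukaya categories has a split-generator.

\end{document}
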